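\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\aff}{\mathfrak{aff}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\kk}[1]{k[[#1]]}
\newcommand{\Fp}[1]{\F_p[[#1]]}
\newcommand{\maps}{\colon}
\DeclareMathOperator{\Ad}{Ad}
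\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Iwasawa algebras and mod $p$ cochains]{Iwasawa algebras: recovering $p$-adic Lie groups from mod $p$ cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the modular isomorphism problem for a large class of infinite groups. For odd $p$, a $p$-adic analytic pro-$p$ group with no nontrivial finite normal subgroup is determined among all pro-$p$ groups by its completed group algebra over $\F_p$, provided that its Lie algebra does not split off the nonabelian Lie algebra of dimension two. The proviso holds for every unimodular group, in particular for nilpotent and reductive ones.

For semisimple groups, and for Poincar\'e duality groups with small centralizers, we prove a stronger statement at every prime: each isomorphism of completed group algebras is a group isomorphism followed by an inner automorphism.

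As an application, the associative algebra of mod $p$ cochains on a space determines the pro-$p$ completion of its fundamental group whenever this completion is one of the groups above.
\end{abstract}
\maketitle

\section{Introduction}

How much of the fundamental group of a space is encoded in the cup product on its mod $p$ cochains? Gadish's theory of letter-braiding \cite{gadish} gives the first half of an answer. If $\pi_1(X,*)$ is finitely generated with pro-$p$ completion $G$, then the bar cohomology $\H^0_{Bar}(X;\F_p)$ is the continuous dual of the completed group algebra
\[
\Fp{G}=\varprojlim_U \F_p[G/U].
\]
To single out $G$ inside this algebra one ordinarily uses the coproduct. As Gadish points out, the coproduct comes from the $E_\infty$-structure on cochains and is not part of their associative structure.

The second half of the question is therefore algebraic: does the algebra $\Fp{G}$, with no coproduct, determine $G$? For finite $G$ this is the modular isomorphism problem, which dates from the 1950s. Its answer is negative for $p=2$ \cite{GMR} and unknown for odd $p$. In this work we treat groups of positive dimension, chiefly the compact $p$-adic Lie groups, for which $\Fp{G}$ is known as the \emph{Iwasawa algebra}.

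\subsection{Main Results}

Let $\aff$ denote the Lie algebra over $\Q_p$ with basis $x,t$ and bracket $[x,t]=t$. Our main result is the following.

\begin{theorem}[Isomorphism theorem]\label{thm:main}
Let $p$ be odd, and let $G$ be a $p$-adic analytic pro-$p$ group with no nontrivial finite normal subgroup. Assume that $\aff$ is not a direct factor of the Lie algebra of $G$. Then for every pro-$p$ group $H$,
\[
\Fp{G}\cong \Fp{H}\quad\Longrightarrow\quad G\cong H.
\]
\end{theorem}

A direct factor $\aff$ supplies an element $x$ with $\operatorname{tr}(\ad x)\neq0$. So the assumption holds whenever the Lie algebra is unimodular, for example nilpotent, reductive or perfect. The condition on finite normal subgroups says exactly that $\Fp{G}$ is a prime ring \cite{AB-prime}. Dropping it would amount to solving the problem for finite groups as well, which we do not do.

The proof begins with a theorem that uses no analytic structure. Say that a pro-$p$ group is \emph{virtually $PD^n$} if it has an open subgroup that is a Poincar\'e duality group of dimension $n$. Analytic groups of dimension $n$ are examples.

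\begin{definition}
Let $G$ be virtually $PD^n$. An element $g\in G$ is \emph{exceptional} if its centralizer has virtual cohomological dimension $\vcd C_G(g)\geq n-1$. Let $E(G)$ be the closed normal subgroup generated by the exceptional elements.
\end{definition}

Let $k$ be a field of characteristic $p$. Suppose that $G$ and $H$ are given surjections onto a group $Q$, with kernels $N$ and $N'$. An isomorphism $\psi\maps\kk{G}\to\kk{H}$ is \emph{graded by $Q$} if $\psi(g\,\kk{N})=h\,\kk{N'}$ whenever $g$ and $h$ have the same image in $Q$. For a unit $u$, write $\inn(u)$ for the automorphism $a\mapsto uau^{-1}$.

\begin{theorem}[Grading theorem]\label{thm:grading}
Let $p$ be any prime, let $k$ be algebraically closed, and let $G$ be virtually $PD^n$. For every pro-$p$ group $H$ and every isomorphism $\varphi\maps\kk{G}\to\kk{H}$, there are a surjection $H\to G/E(G)$ and a unit $u\in\kk{G}$ such that $\varphi\circ\inn(u)$ is graded by $G/E(G)$.
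\end{theorem}

When only the identity is exceptional, this describes all isomorphisms.

\begin{theorem}[Rigidity]\label{thm:rigidity}
Let $p$ be any prime and $k$ any field of characteristic $p$. Suppose that $G$ is virtually $PD^n$ and $E(G)=1$. Then every isomorphism $\kk{G}\to\kk{H}$, with $H$ a pro-$p$ group, is a group isomorphism $G\to H$ followed by an inner automorphism.

This applies to every analytic pro-$p$ group with semisimple Lie algebra and no nontrivial finite normal subgroup.
\end{theorem}

Exceptional elements really do produce further automorphisms, as Example \ref{ex:heisenberg} shows. The next theorem says that these cannot change the isomorphism type of the group.

\begin{theorem}[Exceptional subgroups of class two]\label{thm:class-two}
Let $p$ be odd and let $G$ be virtually $PD^n$. Suppose that $E(G)$ is finitely generated, torsion-free and nilpotent of class at most two. If $H$ is a pro-$p$ group with $\Fp{G}\cong\Fp{H}$, then $G\cong H$.
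\end{theorem}

Theorem \ref{thm:main} follows, because its hypotheses force $E(G)$ to have this form (Proposition \ref{prop:exceptional}).

\subsection{First examples, motivation and background}

The classical invariants of a modular group algebra are ranks of subquotients and the graded algebra of the radical filtration. These say very little about Iwasawa algebras.

\begin{example}
Let $p$ be odd. For $a\in\Z_p$, let $G_a=\Z_p^3\rtimes\Z_p$, where a generator acts by
\[
\operatorname{diag}\big(e^{p},\,e^{pa},\,e^{-p(1+a)}\big).
\]
These groups are uniform of dimension four. So for every $a$ the graded algebra of $\Fp{G_a}$ is a polynomial ring, and the mod $p$ cohomology is an exterior algebra, on four generators \cite{lazard}. Yet the Lie algebra of $G_a$ determines the ratio $(1:a:-1-a)$ up to reordering. By Theorem \ref{thm:main}, this $p$-adic parameter can be recovered from an algebra of characteristic $p$.
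\end{example}

\begin{example}\label{ex:heisenberg}
Let $G$ be the Heisenberg group over $\Z_p$, with generators $x$ and $y$. For any power series $f$ in $x-1$ with $f\equiv 1$ modulo $(x-1)^2$, the assignment $x\mapsto x$, $y\mapsto yf$ extends to an automorphism of $\Fp{G}$. For most $f$ it fails to preserve the group even after abelianization. It is a twist along $C_G(x)$, which has codimension one.
\end{example}

The idea of the proof is that twists of this kind are the only source of flexibility. A character $\chi\maps G\to\F_p$ defines a derivation $\partial_\chi(g)=\chi(g)g$, whose kernel is the group algebra of $\ker\chi$. Poincar\'e duality shows that outer derivations are supported on $E(G)$. It follows that $\partial_\chi$ is central among them when $\chi$ vanishes on $E(G)$, and this property transfers to any other group basis. Iterating gives Theorem \ref{thm:grading}.

Over the remaining subgroup of class two, we view an isomorphism as a bimodule. The bimodule turns out to be free of rank one over a suitable \emph{abelian} group, so it is described by a cocycle of units in a commutative algebra. Taking winding numbers of these units produces the graph of a group isomorphism.

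\subsection{First Applications}

We can now answer the opening question for the groups considered here.

\begin{cor}[Cochains determine the group]\label{cor:cochains}
Let $X$ and $Y$ be connected pointed spaces with finitely generated fundamental groups. Suppose that the pro-$p$ completion of $\pi_1(X,*)$ satisfies the hypotheses of Theorem \ref{thm:main}, \ref{thm:rigidity} or \ref{thm:class-two}. If $C^*(X;\F_p)$ and $C^*(Y;\F_p)$ are quasi-isomorphic as augmented associative algebras, then the two fundamental groups have isomorphic pro-$p$ completions.
\end{cor}

For odd $p$ this applies to every compact nilmanifold $X$. There is also a consequence for finite quotients. Write $\m$ for the augmentation ideal and $D_i(G)=G\cap(1+\m^i)$ for the mod $p$ dimension series.

\begin{cor}[Bounded weight suffices]\label{cor:truncated}
Let $G$ satisfy the hypotheses of one of the same three theorems. For every $i$ there exists $j$ such that, for every pro-$p$ group $H$,
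\[
\Fp{G}/\m^j\cong\Fp{H}/\m^j\quad\Longrightarrow\quad G/D_i(G)\cong H/D_i(H).
\]
\end{cor}

The left-hand side is dual to an isomorphism between the coalgebras of letter-braiding invariants of weight less than $j$.

\subsection{Related work}

The history of the finite problem is surveyed by Margolis \cite{margolis}. For recent positive results see \cite{GM,KS,tuzzolo}. Over $\Z_p$, finite $p$-groups are rigid by the theorems of Roggenkamp--Scott \cite{RS} and Weiss \cite{weiss}, and Theorem \ref{thm:rigidity} has the same shape in characteristic $p$. We know of no earlier result on the isomorphism problem for nonabelian mod $p$ Iwasawa algebras. Their ring theory is surveyed in \cite{AB-survey}, and Sorensen \cite{sorensen} studies the Koszul dual $A_\infty$-algebras.

On the topological side, Mandell \cite{mandell} recovers nilpotent spaces from $E_\infty$-cochains. In characteristic zero, Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW} show that the associative structure already suffices, and that completed enveloping algebras determine nilpotent Lie algebras. Their argument rests on a splitting that is not available in characteristic $p$.

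Several of our ingredients have precedents. The derivations $\partial_\chi$ are used by Ardakov--Wei--Zhang \cite{AWZ}, and the degree zero part of Lemma \ref{lem:vanishing} is in the spirit of Ardakov's description of the center \cite{ardakov}. The link between tori of outer derivations and coverings is studied by Briggs--Rubio y Degrassi \cite{BR}. Lemma \ref{lem:normalizer} is a version of Coleman's lemma \cite{coleman}. Lemma \ref{lem:commutator} combines the $p$-adic logarithm, as in Oliver \cite{oliver}, with Higman's argument on torsion units \cite{higman}. The use of an antidiagonal in \S\ref{sec:linearization} imitates the Cayley transform, and passing from isomorphisms to automorphisms of a product is a familiar device for group rings.

\section{Algebraic preliminaries}\label{sec:prelims}

Subgroups are closed and all maps are continuous. Unless stated otherwise, $k$ is an algebraically closed field of characteristic $p$.

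\subsection{Completed group algebras}
For a profinite space $K=\varprojlim K_\alpha$, put $\kk{K}=\varprojlim k[K_\alpha]$. This space is linearly compact, so continuous linear maps between such spaces have closed image. If $G$ is a pro-$p$ group, then $\kk{G}$ is a local algebra with augmentation $\epsilon$ and maximal ideal $\m$. Every isomorphism preserves $\epsilon$. The group $G$ is finitely generated exactly when $\m/\m^2$ is finite dimensional, and then the topology is $\m$-adic.

A derivation $D$ of $\kk{G}$ is the same as a cocycle $g\mapsto D(g)g^{-1}$ for the conjugation action. Inner derivations $\ad w$ correspond to coboundaries. A homomorphism $\chi\maps G\to k$ gives the derivation $\partial_\chi(g)=\chi(g)g$. These derivations commute, and $\partial_\chi^p=\partial_{\chi^p}$, where $\chi^p$ is the pointwise power. The functionals $\epsilon\partial_\chi$ make up the dual of $\m/\m^2$.

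\subsection{Poincar\'e duality and analytic groups}\label{sec:facts}
We use the following standard results.
\begin{enumerate}
\item Open subgroups of a $PD^n$ pro-$p$ group $U$ are $PD^n$. For a finite dimensional $\kk{U}$-module $P$, the space $\H^j(U,P)$ is dual to $\H^{n-j}(U,P^*)$ \cite[I.4.5]{serre}.
\item An analytic pro-$p$ group of dimension $n$ is virtually $PD^n$. Its closed subgroups are analytic, and their virtual cohomological dimension equals their dimension \cite{lazard}.
\item A finitely generated pro-$p$ group $G$ is analytic if and only if $\dim\kk{G}/\m^j$ is bounded by a polynomial in $j$ (\cite{lazard}, see \cite[Interlude A]{DDMS}).
\end{enumerate}

Let $G$ be analytic, with Lie algebra $\g$, and let $\z$ be the center of $\g$. The centralizer of $g$ has Lie algebra $\ker(\Ad g-1)$. Hence
\[
g\text{ is exceptional}\iff \operatorname{rank}(\Ad g-1)\leq1.
\]
Every $g$ has a logarithm $\log g=p^{-j}\log(g^{p^j})\in\g$, for $j$ large, and $\log\Ad g=\ad\log g$. Write $\Delta(G)=\ker\Ad$ for the subgroup of elements whose centralizer is open.

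\begin{lemma}\label{lem:FC}
Suppose that $G$ is analytic with no nontrivial finite normal subgroup. Then $\Delta=\Delta(G)$ is a free abelian pro-$p$ group with $\Q_p\otimes\Delta=\z$, and $C_G(\Delta)$ is open. If $p$ is odd, then $E(G)\subseteq C_G(\Delta)$.
\end{lemma}
\begin{proof}
As $\Delta$ is finitely generated, its centralizer is open. So $\Delta$ is central-by-finite, and its commutator subgroup is finite by Schur's theorem. This subgroup is normal in $G$, hence trivial. The torsion subgroup of $\Delta$ is trivial for the same reason. The Lie algebra of $\Delta$ is $\ker\ad=\z$.

An element acting nontrivially on $\z$ does so with finite $p$-power order. It then has at least $p-1$ eigenvalues different from $1$, so for odd $p$ it is not exceptional.
\end{proof}

\begin{prop}\label{prop:exceptional}
Suppose that $G$ is analytic with no nontrivial finite normal subgroup.
\begin{enumerate}
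\item If $\g$ is semisimple, then $E(G)=1$.
\item If $p$ is odd and $\aff$ is not a direct factor of $\g$, then $E(G)$ is torsion-free and nilpotent of class at most two.
\end{enumerate}
\end{prop}
\begin{proof}
Let $S$ be the set of $x\in\g$ with $\operatorname{rank}(\ad x)\leq1$ and $(\ad x)^2=0$, and let $\n$ be its span. This contains $\z$, and it is an ideal because $S$ is stable under $\Ad G$.

We claim that $\n$ has class at most two. Take $x,x',x''\in S$ with $z=[x,x']\neq0$. Then $z$ spans the images of $\ad x$ and of $\ad x'$. If $x''$ commutes with both $x$ and $x'$, it commutes with $z$. Otherwise $z$ lies in the image of $\ad x''$, and again $[x'',z]=0$. This proves the claim.

Now let $g$ be exceptional. If $\Ad g$ is unipotent, then $\ad\log g=\Ad g-1$. So $\log g\in S$ and $\Ad g\in\exp(\ad\n)$.

Otherwise $\g=\mathfrak c\oplus\Q_pt$, where $\mathfrak c$ is the fixed subalgebra of $\Ad g$ and $t$ has eigenvalue $\lambda\in1+p\Z_p$ with $\lambda\neq1$. Comparing eigenvalues shows that $\Q_pt$ is an ideal. If $p$ is odd, then $x=\log g$ is central in $\mathfrak c$ and $[x,t]=(\log\lambda)t\neq0$. Hence $\g$ is the direct product of $\langle x,t\rangle\cong\aff$ and the centralizer of $t$ in $\mathfrak c$.

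A semisimple $\g$ has no nonzero nilpotent ideal. So in case (1) every exceptional element lies in $\Delta(G)$, which is trivial by Lemma \ref{lem:FC}.

In case (2), the group $\Ad E(G)$ lies in the unipotent group $\exp(\ad\n)$. By Lemma \ref{lem:FC}, $E(G)$ is a central extension of $\Ad E(G)$ by a torsion-free group. So it is torsion-free and nilpotent, and its Lie algebra lies in $\n$. A torsion-free nilpotent analytic group has the same class as its Lie algebra.
\end{proof}

\section{General groups}\label{sec:general}

Throughout this section $p$ is any prime, $G$ is virtually $PD^n$, and $E=E(G)$.

\subsection{Support of derivations}

\begin{lemma}\label{lem:vanishing}
Let $i\in\{0,1\}$, and let $K\lhd G$ contain every $g$ with $\vcd C_G(g)\geq n-i$. For every open subgroup $U\leq G$, acting by conjugation,
\[
\H^j\big(U,\kk{G}/\kk{K}\big)=0\quad\text{for }j\leq i.
\]
\end{lemma}
\begin{proof}
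By inflation--restriction we may replace $U$ by an open normal subgroup, and so assume that it is $PD^n$. The continuous dual of the coefficient module is the space of locally constant functions $G\to k$ that vanish on $K$. This is the union of the spaces $C(T,k)$ of locally constant functions on $T=G\setminus KW$, where $W$ runs over open normal subgroups of $G$. Apply Poincar\'e duality to finite dimensional quotients of the coefficient module and pass to the limit. It remains to show that $\H^{n-j}(U,C(T,k))=0$.

For $g\in T$, the stabilizer $C_U(g)$ has cohomological dimension less than $n-i$. By Shapiro's lemma, any class in $\H^{n-j}(U,C(T,k))$ restricts to zero on the orbit of $g$. Cohomology commutes with direct limits, so the class also vanishes on an invariant clopen neighborhood of that orbit. The compact space $T$ is a finite disjoint union of invariant clopen subsets of such neighborhoods, so the class is zero.
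\end{proof}

\begin{cor}\label{cor:support}
Let $U\leq G$ be an open subgroup containing $E$.
\begin{enumerate}
\item The centralizer of $\kk{U}$ in $\kk{G}$ is contained in $\kk{E}$.
\item If $\chi\maps U\to\F_p$ vanishes on $E$, then $[\partial_\chi,D]$ is inner for every derivation $D$ of $\kk{U}$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) is the case $j=0$ of the lemma, with $K=E$. For (2), apply the case $j=1$ to the group $U$, whose exceptional elements lie in $E$. It shows that $D$ differs by an inner derivation from some $D_0$ with $D_0(g)\in\kk{E}\,g$ for all $g\in U$. Such a $D_0$ commutes with $\partial_\chi$.
\end{proof}

\subsection{Recognizing characters}
Property (2) makes no reference to the group basis. It is strong enough to recognize $\partial_\chi$ in any other basis.

\begin{prop}\label{prop:characters}
Let $\Lambda=\kk{U}=\kk{U'}$ for finitely generated pro-$p$ groups $U$ and $U'$. Let $\chi\maps U\to\F_p$ be a character such that $[\partial_\chi,D]$ is inner for every derivation $D$. Then there are a character $\chi'\maps U'\to\F_p$ and a unit $u\in\Lambda$ with
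\[
\partial_\chi=\inn(u)\circ\partial_{\chi'}\circ\inn(u)^{-1}.
\]
\end{prop}
\begin{proof}
Define $\chi'\maps U'\to k$ by $\epsilon\partial_{\chi'}=\epsilon\partial_\chi$, and put $D=\partial_\chi-\partial_{\chi'}$. Thus $\epsilon D=0$.

We first show that $D$ is inner. For every $\eta\maps U'\to k$, the derivation $[D,\partial_\eta]=[\partial_\chi,\partial_\eta]$ is inner, so it is killed by $\epsilon$. Hence $\epsilon\partial_\eta D=0$ for all $\eta$, which means that $D(\Lambda)\subseteq\m^2$. Therefore $D(\m^j)\subseteq\m^{j+1}$ for all $j$, and $D^{j}\to0$.

Inner derivations form a restricted ideal, modulo which $\partial_\chi$ and $\partial_{\chi'}$ commute. So $D^p\equiv\partial_\chi-\partial_{\chi'^p}$ modulo this ideal. Applying $\epsilon$ gives $\chi'^p=\chi'$. Thus $\chi'$ takes values in $\F_p$, and $D\equiv D^p\equiv D^{p^2}\equiv\cdots$. The inner derivations are the image of the linearly compact space $\Lambda$, so they form a closed subspace. In the limit we get $D=\ad w$ for some $w\in\Lambda$.

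Write $\partial=\partial_{\chi'}$, and let $L_a$ and $R_a$ denote left and right multiplication by $a$. The operator $\theta=\partial+L_w$ on $\Lambda$ satisfies
\[
[\theta,L_a]=L_{\partial_\chi a},\qquad[\theta,R_a]=R_{\partial a}.
\]
Since $\partial_\chi^p=\partial_\chi$ and $\partial^p=\partial$, the operator $\theta^p-\theta$ commutes with every $L_a$ and $R_a$. It is therefore multiplication by a central element $z$. It also commutes with $\theta$, so $\partial z=0$.

As $k$ is algebraically closed, Hensel's lemma gives a power series $c$ in $z-\epsilon(z)$ with $c^p-c=z$. This element is central and $\partial c=0$. Replacing $w$ by $w-c$, we may assume that $\theta^p=\theta$.

Now write $1\in\Lambda$ as a sum of eigenvectors of $\theta$. Since $\Lambda$ is local, one of them is a unit $u$. From $\partial u+wu=ju$ with $j\in\F_p$ we get
\[
\partial_\chi=\partial+\ad w=\partial-\ad\big((\partial u)u^{-1}\big)=\inn(u)\circ\partial\circ\inn(u)^{-1}.\qedhere
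\]
\end{proof}

\subsection{Gradings and rigidity}

\begin{lemma}\label{lem:normalizer}
Let $U$ be an open subgroup of a pro-$p$ group $H$, and suppose that $\kk{U}$ contains its centralizer in $\kk{H}$. Then every unit $v$ normalizing $\kk{U}$ lies in $h\,\kk{U}$ for some $h\in N_H(U)$.
\end{lemma}
\begin{proof}
Let $\alpha$ be the automorphism of $\kk{U}$ given by $va=\alpha(a)v$. For $x\in U$ we have $xv=v\alpha^{-1}(x)$ and $\epsilon(\alpha^{-1}(x))=1$. So the image of $v$ in $k[H/U]$ is $U$-invariant. Its coefficients sum to $\epsilon(v)\neq0$, while nontrivial orbits contribute zero. Hence some $U$-fixed coset $hU$ has a nonzero coefficient, and $h$ normalizes $U$.

The subspace $h\,\kk{U}$ is a direct summand of $\kk{H}$ as a $\kk{U}$-bimodule. So the component $v_h$ of $v$ in it satisfies $v_ha=\alpha(a)v_h$, and $v_h$ is a unit by the choice of $h$. Then $v^{-1}v_h$ centralizes $\kk{U}$, hence is a unit of $\kk{U}$. This gives $v\in h\,\kk{U}$.
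\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grading}]
Choose open normal subgroups $G=G_0\supset G_1\supset\cdots$, each of index $p$ in the one before, with intersection $E$. The chain is finite if $E$ is open. We construct open subgroups $H=H_0\supset H_1\supset\cdots$ and units $u_i\in\kk{G_i}$ such that
\[
\varphi_i=\varphi\circ\inn(u_0\cdots u_{i-1})\quad\text{maps}\quad\kk{G_i}\text{ onto }\kk{H_i}.
\]
Given $\varphi_i$, use it to identify $\kk{G_i}$ with $\kk{H_i}$. Let $\chi\maps G_i\to\F_p$ have kernel $G_{i+1}$. By Corollary \ref{cor:support} and Proposition \ref{prop:characters}, conjugation by some unit $u_i$ carries $\ker\partial_\chi=\kk{G_{i+1}}$ onto $\ker\partial_{\chi'}$, for some character $\chi'\maps H_i\to\F_p$. Put $H_{i+1}=\ker\chi'$.

We are free to multiply $u_i$ on the right by a unit of $\kk{E}$. Choose open normal subgroups $W_i$ that decrease to $1$ slowly enough that $G_i\subseteq EW_i$. The image of $\kk{G_i}$ in $k[G/W_i]$ is then the image of $\kk{E}$, so we can arrange that $u_i$ maps to $1$ there. The product $u=u_0u_1\cdots$ now converges, and its tail $u_iu_{i+1}\cdots$ lies in $\kk{G_i}$. Thus $\psi=\varphi\circ\inn(u)$ maps $\kk{G_i}$ onto $\kk{H_i}$ for every $i$.

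For $g\in G$, the unit $\psi(g)$ normalizes $\kk{H_i}$. This subalgebra contains its centralizer, since $\kk{G_i}$ does by Corollary \ref{cor:support}. By Lemma \ref{lem:normalizer}, $\psi(g)\in h\,\kk{H_i}$ for some $h$ normalizing $H_i$. Every coset of $H_i$ occurs in this way, because $\psi(G)$ spans a dense subspace. So $H_i$ is normal, and $g\mapsto hH_i$ induces an isomorphism $G/G_i\cong H/H_i$ by which $\psi$ is graded. Passing to the limit over $i$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Extend scalars to an algebraic closure $\ol k$ and apply Theorem \ref{thm:grading}. As $E=1$, the isomorphism $\psi=\varphi\circ\inn(u)$ sends each $g\in G$ to a scalar multiple of an element of $H$. The scalar is $1$, since $\psi$ preserves augmentations. So $\psi$ is induced by a group isomorphism.

The unit $v=\varphi(u)$ satisfies $\psi(g)v=v\varphi(g)$ for all $g\in G$. These equations are linear in $v$ and defined over $k$. Apply to the coefficients of $v$ a $k$-linear map $\ol k\to k$ that sends $\epsilon(v)$ to $1$. The result is a unit of $\kk{H}$ satisfying the same equations.

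The last assertion is Proposition \ref{prop:exceptional}(1).
\end{proof}

\section{Groups of class two}\label{sec:class-two}

From now on $p$ is odd and $k=\ol{\F}_p$. Let $\mathcal O$ be the ring of Witt vectors of $k$.

\subsection{Central commutators}

\begin{lemma}\label{lem:commutator}
Let $P$ be a finite $p$-group with center $Z$. If $v\in kZ$ is a commutator of two units of $kP$, then $v\in Z$.
\end{lemma}
\begin{proof}
Scale the two units to have augmentation $1$, lift them to $\mathcal OP$, and let $w$ be the commutator of the lifts. Lift $v$ to $\tilde v\in\mathcal OZ$ with augmentation $1$. Then $w=\tilde v(1+pa)$ for some $a\in\mathcal OP$.

The logarithm converges in $\mathcal O[1/p]P$ on units whose augmentation is $1$ modulo $p$. In every representation $\operatorname{tr}\log=\log\det$, so the logarithm is additive modulo the span of the elements $xy-yx$. Let $T$ be the linear projection that keeps only the coefficients of elements of $Z$. It kills this span. Therefore
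\[
0=T\log w=\log\tilde v+T\log(1+pa),
\]
and $\log\tilde v\in p\,\mathcal OZ$. The unit $t=\tilde v\exp(-\log\tilde v)$ of $\mathcal OZ$ thus lifts $v$, and has augmentation $1$ and logarithm $0$. So every character of $Z$ sends $t$ to a root of unity of $p$-power order.

Let $t_z\neq0$ be a coefficient of $t$. It is the average of the roots of unity $\rho(tz^{-1})$ over all characters $\rho$ of $Z$. So it lies in a field $\Q(\mu_{p^m})$ and is integral away from $p$. It is also integral at the unique prime above $p$, because $t_z\in\mathcal O$. All its complex conjugates have absolute value at most $1$, and their product is a nonzero integer, so these absolute values equal $1$. The roots of unity being averaged must then coincide, and the trivial character shows that they equal $1$. Hence $t=z$.
\end{proof}

For a nilpotent pro-$p$ group $N$, let $C(N)$ be the preimage in $N$ of the torsion subgroup of $N/[N,N]$.

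\begin{prop}\label{prop:center}
Let $N$ be a finitely generated torsion-free pro-$p$ group of class at most two, and let $\psi\maps\kk{N}\to\kk{N'}$ be an isomorphism. Then $N'$ is finitely generated and torsion-free of class at most two. The subgroups $C(N)$ and $C(N')$ are central, and $\psi$ maps the first onto the second.
\end{prop}
\begin{proof}
The group $N'$ is analytic by \S\ref{sec:facts}(3). Its cohomological dimension is that of $N$, which is finite, so $N'$ is torsion-free.

For $g\in N$, the map $x\mapsto[g,x]$ is a homomorphism to a torsion-free group. Hence $\Delta(N)=Z(N)$, and $N/Z(N)$ is torsion-free. In particular $C(N)$ is central. By Lemma \ref{lem:vanishing} with $i=0$, the centralizer of any open subgroup of $N$ in $\kk{N}$ is $\kk{Z(N)}$.

Next we find the center of $\kk{N'}$. Let $\Delta'=\Delta(N')$ and $U'=C_{N'}(\Delta')$. By Lemma \ref{lem:FC}, $U'$ is open and contains both $\Delta'$ and $E(N')$. Theorem \ref{thm:grading}, applied to $N'$, gives an isomorphism $\kk{N'}\to\kk{N}$ taking $\kk{U'}$ onto $\kk{U}$ for some open $U\leq N$. The image of $\Delta'$ centralizes $U$, so it is central in $\kk{N}$. Thus $\Delta'=Z(N')$, and by Lemma \ref{lem:vanishing} the center of $\kk{N'}$ is $\kk{Z(N')}$.

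If $c\in N$ is a commutator, then $\psi(c)$ is a commutator of units and lies in $\kk{Z(N')}$. Applying Lemma \ref{lem:commutator} in every finite quotient of $N'$ gives $\psi(c)\in Z(N')$. So $\psi([N,N])$ is a subgroup of $Z(N')$. The elements $c'-1$ with $c'\in\psi([N,N])$ generate the kernel of the abelianization of the algebra $\kk{N'}$. Hence $\psi([N,N])=[N',N']$, and $N'$ has class at most two.

Finally, let $c\in C(N)$. Then $\psi(c)\in\kk{Z(N')}$ has a $p$-power that lies in $[N',N']$. On $\kk{Z(N')}$, the $p$-th power map raises coefficients to the $p$-th power and pushes forward along the injection $z\mapsto z^p$. So $\psi(c)$ is itself a group element, and it lies in $C(N')$. The reverse inclusion follows by symmetry.
\end{proof}

\subsection{Winding numbers}

Let $M$ be an abelian pro-$p$ group and $u\in\kk{M}$ a unit of augmentation $1$. Its \emph{linear part} $\omega(u)\in k\otimes M=\m/\m^2$ is the class of $u-1$. For $\chi\maps M\to\F_p$ we have $\chi(\omega(u))=\epsilon\partial_\chi(u)$. The linear part only sees $M/pM$. The next lemma lifts it equivariantly, up to a power of Frobenius.

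\begin{lemma}\label{lem:winding}
Let $A=(\Z/p^n)^m$. There is an $\Aut(A)$-equivariant homomorphism
\[
w\maps(1+\m)\longrightarrow\mathcal O\otimes A,\qquad \m\subset kA,
\]
such that $w(a)=1\otimes a$ for $a\in A$, and $\chi(w(u))=\chi(\omega(u))^{p^n}$ in $k$ for every $\chi\maps A\to\F_p$.
\end{lemma}
\begin{proof}
Write $A$ additively and denote the basis elements of its group ring by $[a]$. Let $d\maps\mathcal OA\to\mathcal OA\otimes A$ be the derivation $d[a]=[a]\otimes a$. Define the \emph{winding number} $w(u)$ to be the coefficient of $[0]$ in $\tilde u^{-1}d\tilde u$, where $\tilde u\in\mathcal OA$ lifts $u$.

Two lifts differ by a factor $\exp(pb)$, which changes $\tilde u^{-1}d\tilde u$ by $p\,db$. The coefficient of $[0]$ in $db$ is zero, so $w$ is well defined. It is visibly an equivariant homomorphism with $w(a)=1\otimes a$.

Put $\partial=\partial_\chi$ and $f=u^{-1}\partial u=\sum_af_a[a]$. Then $\chi(w(u))=f_0$ and $\chi(\omega(u))=\sum_af_a$. The operator $\partial+f$ on $kA$ is conjugate to $\partial$, so it equals its own $p$-th power. Jacobson's identity $(\partial+f)^p=\partial^p+f^p+\partial^{p-1}(f)$ now gives
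\[
\sum_af_a^p\,[pa]=f^p=f-\partial^{p-1}(f)=\sum_{\chi(a)=0}f_a[a].
\]
Let $s_j$ be the sum of the $f_a$ with $p^ja=0$. For $j<n$, the character $\chi$ vanishes on all such $a$. Summing their coefficients on both sides yields $s_{j+1}^p=s_j$. Hence $s_0=s_n^{p^n}$, as required.
\end{proof}

\begin{prop}\label{prop:complement}
Let $X$ be a finitely generated pro-$p$ group with a normal subgroup $M\cong\Z_p^m$. Let $V$ be a $\kk{X}$-module that is free of rank one over $\kk{M}$, with generator $v$, and write $\xi v=u(\xi)v$ for $\xi\in X$. Then $M$ has a complement $\Sigma$ in $X$ with the following property:
\begin{equation}\label{eq:complement}
\text{if }\xi\in\Sigma,\ \chi\in\Hom(M,\F_p)\text{ and }\chi(\omega(u(\xi)))\in\F_p,\quad\text{then }\chi(\omega(u(\xi)))=0.
\end{equation}
\end{prop}
\begin{proof}
The pro-$p$ group $X$ acts trivially on the line $V/\m V$, so $u(\xi)\in1+\m\subset\kk{M}$. We have $u(\xi\eta)=u(\xi)\cdot{}^{\xi}u(\eta)$, and $u$ restricts to the inclusion on $M$.

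Fix $n$, and choose a linear retraction $\mathcal O/p^n\to\Z/p^n$. Reduce $u$ to $k[M/p^nM]$, take its winding number, and apply the retraction. By Lemma \ref{lem:winding}, this gives a crossed homomorphism $r\maps X\to M/p^nM$ such that
\begin{itemize}
\item $r$ restricts to the natural projection on $M$, and
\item $\chi(r(\xi))=\chi(\omega(u(\xi)))$ whenever the right-hand side lies in $\F_p$.
\end{itemize}
The crossed homomorphisms with these two properties form, as $n$ varies, an inverse system of nonempty finite sets. An element of the inverse limit is a crossed homomorphism $X\to M$ that is the identity on $M$. Its kernel $\Sigma$ is a complement to $M$ and satisfies \eqref{eq:complement}.
\end{proof}

\subsection{Linearization}\label{sec:linearization}

Fix a finitely generated pro-$p$ group $Q$, acting on a free $\Z_p$-module $C$ of finite rank.

\begin{definition}
A \emph{$(Q,C)$-extension} is a pro-$p$ group $G$ with normal subgroups $C\leq N$ and an identification $G/N=Q$, such that $C$ is central in $N$ and carries the given action of $Q$, and $B=N/C$ is free abelian of finite rank.
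\end{definition}

The commutator defines a $Q$-equivariant alternating form $\pi\maps B\times B\to C$. For a finitely generated $\Z_p$-module $B$ with an action of $Q$, let $\ol B$ denote the coinvariants of $B/pB$. By Nakayama's lemma, an equivariant map $f$ is surjective as soon as the induced map $\ol f$ is.

Let $G_1$ and $G_2$ be $(Q,C)$-extensions, with data $N_i,B_i,\pi_i$. Let $\psi\maps\kk{G_1}\to\kk{G_2}$ be graded by $Q$ and restrict to the identity on $C$. It induces an isomorphism $\kk{B_1}\to\kk{B_2}$, and on $\m/\m^2$ an isomorphism
\[
J\maps k\otimes B_1\to k\otimes B_2.
\]
Conjugation by units of $\kk{N_2}$ acts trivially on $k\otimes B_2$, so $J$ is $Q$-equivariant. We call $\psi$ \emph{admissible} if, in addition to the above, the induced map $\ol J\maps k\otimes\ol B_1\to k\otimes\ol B_2$ is defined over $\F_p$.

\begin{prop}\label{prop:cayley}
Let $\psi$ be admissible. Suppose that $h\maps(B_1,\pi_1)\to(B_2,\pi_2)$ is a $Q$-equivariant isometry such that $\ol J+\ol h$ is invertible. Then there is a group isomorphism $G_1\to G_2$ that induces the identity on $Q$ and on $C$, and induces $\ol J$ on $\ol B_1$.
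\end{prop}
\begin{proof}
Consider the groups
\[
X=(G_1\times_QG_2)/\{(c,c):c\in C\}\quad\supseteq\quad X_0=(N_1\times N_2)/\{(c,c):c\in C\}.
\]
Since $\psi$ is graded and fixes $C$, the group $X$ acts on $V=\kk{N_2}$ by
\[
(g_1,g_2)\cdot a=\psi(g_1)\,a\,g_2^{-1}.
\]
Embed $C$ in $X_0$ by $c\mapsto(c,1)$, so that it acts on $V$ by multiplication. Then $X_0/C=B_1\oplus B_2$, with commutator form $\pi_1\perp-\pi_2$.

Let $M\leq X_0$ be the preimage of the antidiagonal $\{(x,-hx):x\in B_1\}$. It is abelian because $h$ is an isometry, and normal in $X$ because $h$ is equivariant. It is an extension of $B_1$ by $C$, hence free abelian of finite rank. We identify $M/C$ with $B_1$.

We claim that $V$ is free over $\kk{M}$ on the generator $1$. The map $\kk{M}\to V$, $a\mapsto a\cdot1$, is a map of topologically free $\kk{C}$-modules. Modulo the augmentation ideal of $C$, it becomes the algebra homomorphism
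\[
\kk{B_1}\to\kk{B_2},\qquad x\mapsto\psi(x)\,h(x).
\]
This is a map of power series rings with linear part $J+h$, which is invertible by Nakayama's lemma. So it is an isomorphism, and the claim follows by Nakayama's lemma over $\kk{C}$.

Let $\Sigma$ be the complement to $M$ given by Proposition \ref{prop:complement}. Let $L$ be the image of $\Sigma\cap X_0$ in $B_1\oplus B_2$. As $\Sigma$ surjects onto $Q$, this is a $Q$-submodule, and
\begin{equation}\label{eq:splitting}
B_1\oplus B_2=M/C\oplus L.
\end{equation}

Suppose that $\xi\in\Sigma\cap X_0$ has image $(x,y)\in L$. Take linear parts in the equation $\xi\cdot1=u(\xi)\cdot1$. This shows that the image of $\omega(u(\xi))$ in $k\otimes\ol B_1$ is
\[
(\ol J+\ol h)^{-1}(\ol J\ol x-\ol y).
\]
By admissibility this vector is defined over $\F_p$. So \eqref{eq:complement} applies to every character of $M$ that factors through $\ol B_1$, and gives $\ol y=\ol J\ol x$.

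By \eqref{eq:splitting}, $\ol L$ is a subspace of $\ol B_1\oplus\ol B_2$ of dimension $\dim\ol B_2$. It is therefore the whole graph of $\ol J$. By Nakayama's lemma, $L$ surjects onto $B_1$ and onto $B_2$. The three modules are free of the same rank, so both projections are bijective.

Let $\tilde\Sigma\leq G_1\times_QG_2$ be the preimage of $\Sigma$. Its projection to $G_1$ is surjective, since the image contains $C$, covers $B_1$ and covers $Q$. Suppose that $(1,g_2)\in\tilde\Sigma$. Then $g_2\in N_2$, and $L$ meets $0\oplus B_2$ trivially, so $g_2\in C$. Thus $(1,g_2)$ maps into $\Sigma\cap M=1$, which forces $g_2=1$. The same reasoning applies to the other projection. So $\tilde\Sigma$ is the graph of an isomorphism $G_1\to G_2$, and it has the stated properties by construction.
\end{proof}

It remains to supply the isometry $h$. We obtain it by applying Proposition \ref{prop:cayley} to a central product, where a suitable isometry is already at hand.

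\begin{theorem}\label{thm:linearization}
If there is an admissible isomorphism $\psi\maps\kk{G_1}\to\kk{G_2}$, then $G_1\cong G_2$.
\end{theorem}
\begin{proof}
The group
\[
Y=(G_1\times_QG_2)/\{(c,c^{-1}):c\in C\}
\]
is a $(Q,C)$-extension, with module $B_1\oplus B_2$ and form $\pi_1\perp\pi_2$. Consider the involution
\[
a\otimes b\longmapsto\psi^{-1}(b)\otimes\psi(a)
\]
of $\kk{G_1\times G_2}$. It sends each $(g_1,g_2)\in G_1\times_QG_2$ into $(g_1,g_2)\kk{N_1\times N_2}$, and it sends $(c,c^{-1})$ to $(c^{-1},c)$. So it induces an admissible automorphism of $\kk{Y}$. Its linear part $J_Y$, and a convenient equivariant isometry $h_Y$, are
\[
J_Y=\begin{pmatrix}0&J^{-1}\\J&0\end{pmatrix},\qquad h_Y=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Here $(J_Y+h_Y)^2=2$ is invertible. Proposition \ref{prop:cayley} therefore gives an automorphism of $Y$ that is trivial on $Q$ and $C$. It induces an equivariant isometry $\gamma$ of $B_1\oplus B_2$ with $\ol\gamma=\ol J_Y$.

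Let $f\maps B_1\to B_2$ be the corresponding block of $\gamma$, and let $f^\dagger\maps B_2\to B_1$ be the opposite block of $\gamma^{-1}$. These maps are equivariant, and
\[
\pi_2(fx,y)=\pi_1(x,f^\dagger y),\qquad\ol f=\ol J,\qquad\ol{f^\dagger}=\ol J^{-1}.
\]
So $s=f^\dagger f$ satisfies $\pi_1(sx,x')=\pi_2(fx,fx')=\pi_1(x,sx')$, and $\ol s=1$. Since $s$ is equivariant and $Q$ is a pro-$p$ group, $s-1$ is topologically nilpotent. As $p$ is odd, the binomial series for $s^{-1/2}$ converges.

Then $h=fs^{-1/2}$ is equivariant, carries $\pi_1$ to $\pi_2$, and has $\ol h=\ol J$. It is surjective by Nakayama's lemma, hence bijective. Now $\ol J+\ol h=2\ol J$ is invertible, and a second application of Proposition \ref{prop:cayley} gives $G_1\cong G_2$.
\end{proof}

\section{Completing the proof}

The grading theorem required an algebraically closed field, whereas admissibility is a rationality condition. The last step is to check that enough rationality survives.

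\begin{proof}[Proof of Theorem \ref{thm:class-two}]
Put $N=E(G)$ and $Q=G/N$. Extend the given isomorphism to $\varphi\maps\kk{G}\to\kk{H}$. By Theorem \ref{thm:grading}, some $\psi=\varphi\circ\inn(u)$ is graded by $Q$. Let $N'$ be the kernel of $H\to Q$.

By Proposition \ref{prop:center}, $N'$ is finitely generated and torsion-free of class at most two, and $\psi$ identifies $C=C(N)$ with $C(N')$. This identification is $Q$-equivariant, since $\psi(g)\in h\,\kk{N'}$ acts on the center of $\kk{N'}$ as $h$ does. So $G$ and $H$ are $(Q,C)$-extensions, and $\psi$ is the identity on $C$.

Let $\sigma$ denote Frobenius acting on coefficients. It commutes with $\varphi$, so
\[
\sigma\psi\sigma^{-1}=\psi\circ\inn(v),\qquad v=u^{-1}\sigma(u).
\]
Let $U\lhd G$ be open and contain $N$. Both $\psi$ and $\sigma\psi\sigma^{-1}$ map $\kk{U}$ onto the group algebra of the corresponding subgroup of $H$. Hence $v$ normalizes $\kk{U}$. By Corollary \ref{cor:support} and Lemma \ref{lem:normalizer}, $v$ is supported on a single coset of $U$. Letting $U$ shrink to $N$ gives $v\in g\,\kk{N}$ for some $g\in G$.

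It follows that $\sigma J\sigma^{-1}=J\circ g$. The element $g$ acts trivially on coinvariants, so $\ol J$ commutes with $\sigma$ and is defined over $\F_p$. Thus $\psi$ is admissible, and Theorem \ref{thm:linearization} gives $G\cong H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $G$ is virtually $PD^n$, and $E(G)$ is finitely generated, by \S\ref{sec:facts}(2). By Proposition \ref{prop:exceptional}(2), Theorem \ref{thm:class-two} applies.
\end{proof}

The hypothesis on $\aff$ was used only in Proposition \ref{prop:exceptional}. Without it, Theorem \ref{thm:grading} still applies, but $E(G)$ need not be nilpotent.

\begin{problem}
Does Theorem \ref{thm:main} hold when the Lie algebra has a direct factor $\aff$? Does it hold for $p=2$?
\end{problem}

\section{Topological applications}

\subsection{Cochains determine the pro-$p$ fundamental group}

\begin{proof}[Proof of Corollary \ref{cor:cochains}]
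Let $X$ be a connected pointed space with finitely generated fundamental group $\Gamma$, and let $I\lhd\F_p[\Gamma]$ be the augmentation ideal. Gadish's completeness theorem \cite{gadish} states that the letter-braiding pairing is an isomorphism of coalgebras
\[
\H^0_{Bar}(X;\F_p)\cong\varinjlim_j\Hom\big(\F_p[\Gamma]/I^j,\F_p\big).
\]
The left-hand side is a quasi-isomorphism invariant of the augmented algebra $C^*(X;\F_p)$. The dual of the right-hand side is the completed group algebra of the pro-$p$ completion of $\Gamma$. So $X$ and $Y$ give isomorphic completed group algebras, and the relevant theorem applies.
\end{proof}

\subsection{Invariants of bounded weight}

\begin{proof}[Proof of Corollary \ref{cor:truncated}]
Suppose that the claim fails for some $i$, and choose a counterexample $H_j$ for each $j\geq2$. Every $H_j$ has the same number of generators as $G$. So for each $m$, only finitely many groups occur as $H_j/D_m(H_j)$. After passing to a subsequence, we may assume that for each $m$ this quotient is eventually isomorphic to a fixed group $P_m$.

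Then $P_{m+1}/D_m(P_{m+1})\cong P_m$, and $H=\varprojlim P_m$ satisfies $H/D_m(H)\cong P_m$. The algebra $\Fp{H}/\m^m$ depends only on $H/D_m(H)$, so it is isomorphic to $\Fp{G}/\m^m$ for every $m$. These isomorphisms form an inverse system of nonempty finite sets, whence $\Fp{H}\cong\Fp{G}$. Therefore $H\cong G$, and $H_j/D_i(H_j)\cong G/D_i(G)$ for large $j$ in the subsequence. This is a contradiction.
\end{proof}

\end{document}
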